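\documentclass[reqno,12pt]{amsart}

\usepackage{amsmath,amsfonts,amsthm,amssymb}

\DeclareMathOperator\rank{rank}
\DeclareMathOperator\lcm{lcm}
\DeclareMathOperator\Gal{Gal}

\numberwithin{equation}{section}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}

\theoremstyle{definition}
\newtheorem{eg}[thm]{Example}
\newtheorem{definition}[thm]{Definition}
\newtheorem{rmk}[thm]{Remark}

\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\C}{\mathbb C}
\newcommand{\bh}{\mathbf h}
\newcommand{\bn}{\mathbf n}
\newcommand{\bw}{\mathbf w}
\newcommand{\eps}{\varepsilon}

\title[Ridout's inequality for arguments]{Ridout's Inequality Holds for
the Arguments of Algebraic Numbers}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{11J86, 11J61, 37C25, 37A44}

\begin{document}

\begin{abstract}
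If an algebraic number~$\alpha$ of modulus one is not a root of unity,
then~$|\alpha^n-1|$ is bounded below by a negative power of~$n$. All
the exponents known so far grow with the degree of~$\alpha$. We show
that any positive exponent will do, for every~$\alpha$, when the prime
factors of~$n$ lie in a fixed finite set. This is best possible, and it
is the analogue for~$\arg(\alpha)/\pi$ of Ridout's theorem. It follows
from an inequality for linear forms in two logarithms at several places
at once. As a consequence, the logarithm of the number of points of
period~$n$ of an ergodic toral automorphism of entropy~$h$
is~$nh+o(\log n)$ along such~$n$. Moreover, the logistic
map~$x\mapsto4x(1-x)$ has Lyapunov exponent~$\log2$ at every algebraic
point of~$(0,1)$ whose orbit misses the critical point.
\end{abstract}

\maketitle

\section{Introduction}

Let~$\alpha=e^{2\pi i\theta}$ be an algebraic number of modulus one that
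is not a root of unity, and write~$\|x\|$ for the distance from a real
number~$x$ to the nearest integer, so that
\[
4\|n\theta\|\le|\alpha^n-1|\le2\pi\|n\theta\|.
\]
Gelfond~\cite{Gel} proved that these quantities are not exponentially
small in~$n$. Baker's method, as sharpened by Fel'dman~\cite{Fel},
gives~$|\alpha^n-1|\ge n^{-C}$ for~$n\ge2$, with an exponent~$C$ that
grows with both the degree and the height of~$\alpha$. The conjectures
of Lang and Waldschmidt~\cite{Lang} suggest that any~$C>1$ should serve
for large~$n$. Dependence on the height has recently been removed from
problems of this kind. Chudnovsky~\cite{Ch1} showed that an irrational
quotient of logarithms of positive rationals has irrationality exponent
at most~$3$, and Chudnovsky and Chudnovsky~\cite[Th.~1.4]{CC} obtained
the bound~$\rho+2$ for positive algebraic numbers, where~$\rho$ is the
rank of the group generated by the conjugates of the pair. Their
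criterion~\cite[Th.~3.2]{CC} can also be applied to~$\theta$. It then
gives any exponent~$C>\rho(\alpha)+1$, where~$\rho(\alpha)$ is the rank
of the multiplicative group generated by the conjugates of~$\alpha$. This
rank is typically half the degree.

Much stronger bounds are expected when the factorization of~$n$ is
restricted. Fix a finite set~$P$ of primes, write
\[
n^*=|n|\prod_{p\in P}|n|_p
\]
for the part of~$n$ prime to~$P$, and call~$n$ \emph{smooth}
if~$n^*=1$. Ridout~\cite{Rid} proved that a real algebraic
irrational~$x$ satisfies~$\|nx\|>n^{-\eps}$ for all large smooth~$n$,
whatever~$\eps>0$ may be. The number~$\theta$ is transcendental, and to
our knowledge the same inequality has not been established for
any~$\alpha$, even for~$n$ a power of~$2$. Our aim is to prove it for
all~$\alpha$. In fact, for every~$\eps>0$ there is a constant~$c>0$ with
\begin{equation}\label{eq:headline}
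|\alpha^n-1|\ge\frac{c}{n^{\eps}\,(n^*)^{\rho(\alpha)+1}}
\quad\text{for all }n\ge1.
\end{equation}
For smooth~$n$ the degree has disappeared and the exponent is optimal.
We deduce~\eqref{eq:headline} from Theorem~\ref{thm:main}, which also
gives an optimal bound for the approximation of any irrational quotient
of two logarithms of algebraic numbers by ratios of smooth integers, and
bounds for two~$p$-adic logarithms with exponents independent of~$p$.

We do not prove the bound~$n^{-1-\eps}$ for unrestricted~$n$;
inequality~\eqref{eq:headline} yields it only
when~$n^*\le n^{1/(\rho(\alpha)+1)}$. The constants are ineffective. The
proof uses one recent result, the interpolation theorem quoted as
Proposition~\ref{prop:interp}, and is otherwise self-contained.

\section{Ranks and Directions}

For a place~$v$ of~$\Q$, let~$\C_v$ be the completed algebraic closure
of~$\Q_v$, with the usual absolute value~$|\cdot|_v$. Put~$e_\infty=1$,
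and~$e_p=0$ for each prime~$p$. To a rational number~$r=a/b$ in lowest
terms, with~$b\ge1$, we attach a height, a linear form and a character,
\[
H(r)=\max\{|a|,b\},\qquad L_r(x_1,x_2)=bx_2-ax_1,\qquad
\chi_r(y_1,y_2)=y_2^{b}y_1^{-a}.
\]
The distance from~$r$ to the slope of a non-zero vector~$\ell\in\C_v^2$
is measured by
\[
d_v(r,\ell)=\frac{|L_r(\ell)|_v}{H(r)^{e_v}},
\]
which is bounded above as~$r$ varies.

Let~$E$ be a Galois number field, and let~$\Gamma$ be a finitely
generated subgroup of~$(E^\times)^2$ that is stable
under~$\Gal(E/\Q)$ and has rank~$\rho\ge1$. We consider slopes of two
kinds.

\begin{definition}
A \emph{logarithmic direction} at~$v$ is a vector~$\ell\in\C_v^2$
with~$\exp\ell=\iota(g)$ for some embedding~$\iota:E\to\C_v$ and
some~$g\in\Gamma$ of infinite order. The exponential is taken in each
coordinate, and for finite~$v$ both coordinates must lie in its disc of
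convergence. Such a direction has \emph{weight}~$1$.

A \emph{rational direction} at~$v$ is a primitive
vector~$\ell\in\Z^2$. It defines a
subtorus~$T_\ell=\{(\xi^{\ell_1},\xi^{\ell_2})\mid\xi\in E^\times\}$, and
has \emph{weight}~$1+\rank(\Gamma\cap T_\ell)$.
\end{definition}

Thus every weight lies between~$1$ and~$\rho+1$. The result
of~\cite{CC} on two logarithms concerns one logarithmic direction at the
infinite place. What is new here is that finite places and rational
directions are admitted, and that a rational direction can carry a large
weight. It is this weight that cancels the dependence on the degree.

We will need to interpolate at finitely many points of~$\Gamma$. Given
positive rationals~$B,w',w_0$ and~$\bw=(w_1,\dots,w_m)$, assign to a
monomial~$Y^{\bh}X^\gamma$ in~$Y=(Y_1,Y_2)$ and~$X=(X_1,\dots,X_m)$ the
\emph{degree}~$w_0|\bh|+\bw\cdot\gamma$. Assign to a
monomial~$t^\lambda u^\beta$ in~$t=(t_1,t_2)$ and~$u=(u_1,\dots,u_m)$ the
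\emph{order}~$w'|\lambda|+\bw\cdot\beta/B$. All multi-indices are
non-negative, and~$|\cdot|$ denotes the sum of the entries. A
\emph{$D$-jet} is a power series in~$t,u$ taken modulo the terms of
order at least~$D$. We write~$\log(1+t)$ for the
pair~$(\log(1+t_1),\log(1+t_2))$. The following result is due to
Chudnovsky, who developed it from a method introduced in a 2026 preprint
of OpenAI (see the account in~\cite[Sect.~1]{CC}).

\begin{prop}\label{prop:interp}
Let~$m\ge2$ and~$K\ge1$ be integers, and let~$B,w',w_0,\sigma$ be
positive rationals with~$B<1$ and
\begin{equation}\label{eq:volume}
\begin{gathered}
(1+3\sigma)^{m+2}K(w_0/w')^2B^m<1,\qquad
(1+3\sigma)^{m+1}(w_0/w')B^{m-1}<1,\\
(1+3\sigma)^{m-1}B^{m-1}<1,\qquad(1+\sigma)B<1,\qquad
4(m+3)/\sigma<w_0/w'.
\end{gathered}
\end{equation}
There are successive thresholds for the rationals~$w_1,\dots,w_m$, each
depending only on these data and the earlier~$w_i$, above which the
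following holds. Let~$r_1,\dots,r_m$ be distinct non-zero rationals, and
suppose that each~$\chi_{r_i}$ takes distinct values at the~$K$
points~$y_c=(y_{c,1},y_{c,2})\in(\C^\times)^2$. Then, for arbitrarily
large~$D$, the map
\[
F\longmapsto\Bigl(F\bigl(y_{c,1}(1+t_1),\,y_{c,2}(1+t_2),\,
(L_{r_i}(\log(1+t))+u_i)_{i\le m}\bigr)\Bigr)_{c}
\]
from polynomials of degree at most~$D$ to~$K$-tuples of~$D$-jets is
surjective.
\end{prop}

\begin{proof}
See~\cite[Th.~2.1]{CC}, where the statement is given for arbitrary
points~$y_c$ and is reported to be formally verified. There the
form~$L_{r_i}$ is divided by the denominator of~$r_i$; rescaling~$X_i$
and~$u_i$ does not affect surjectivity.
\end{proof}

The condition on the characters is easily met. If~$y$ has infinite
order, then the pairs~$(a,b)\in\Z^2$ with~$y_2^b=y_1^a$ form a group of
rank at most one, so~$\chi_r(y)=1$ for at most one~$r$. Hence, given
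finitely many points no two of which differ by a torsion point, all but
finitely many of the~$\chi_r$ take distinct values on them.

\section{Periodic points}

Let~$T$ be an ergodic automorphism of the~$d$-torus, with
eigenvalues~$\alpha_1,\dots,\alpha_d$ and
entropy~$h=\sum_j\log\max\{1,|\alpha_j|\}$. No eigenvalue is a root of
unity, and the number of points fixed by~$T^n$ is
\begin{equation}\label{eq:fix}
F_n(T)=\prod_{j=1}^d|\alpha_j^n-1|
=\bigl(1+o(1)\bigr)e^{nh}\prod_{|\alpha_j|=1}|\alpha_j^n-1|.
\end{equation}
Gelfond's bound shows that the exponential growth rate is~$h$ (see
Lind~\cite{Lind}), and Fel'dman's bound
gives~$\log F_n(T)=nh+O(\log n)$. Two examples show what is involved in
improving this.

\begin{eg}\label{eg:salem}
Let~$T$ be given by the companion matrix of~$x^4-x^3-x^2-x+1$. The
eigenvalues are~$e^{\pm h}$ and~$\alpha^{\pm1}=e^{\pm2\pi i\theta}$,
where~$2\cos2\pi\theta=(1-\sqrt{13})/2$, and
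\[
F_n(T)=4\bigl(e^{nh}+e^{-nh}-2\bigr)\sin^2\pi n\theta.
\]
Dirichlet's theorem gives~$F_n(T)=O(e^{nh}n^{-2})$ for infinitely
many~$n$, so the error term~$O(\log n)$ cannot be reduced in general.
Along~$n=2^j$, on the other hand, a loss of a power of~$n$ would mean
that the binary expansion of~$\theta$ has infinitely many runs of equal
digits whose length is proportional to their position.
Here~$\rho(\alpha)=2$, and the method of~\cite{CC} leaves room for a run
three times as long as the whole of the expansion before it.
\end{eg}

\begin{eg}\label{eg:logistic}
Let~$f(x)=4x(1-x)$, and let~$x=\sin^2\pi\theta$ be an algebraic number
in~$(0,1)$. Then~$\alpha=e^{2\pi i\theta}$ is algebraic,
since~$\alpha+\alpha^{-1}=2-4x$. Differentiating the
identity~$f^j(\sin^2\pi\theta)=\sin^2(2^j\pi\theta)$ gives
\begin{equation}\label{eq:logistic}
|(f^j)'(x)|=2^j\,\frac{|\alpha^{2^{j+1}}-1|}{|\alpha^2-1|}.
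\end{equation}
The Lyapunov exponent~$\lim_{j}\frac1j\log|(f^j)'(x)|$ is~$\log2$ at
almost every point. For a given point such as~$x=\frac13$, a
bound~$|\alpha^n-1|\ge n^{-C}$ with~$C\ge1$ does not even show that the
lower limit is positive.
\end{eg}

\section{Main Results}

The way in which the weights will be used can be seen in the first
example.

\begin{eg}
In Example~\ref{eg:salem}, let~$\Gamma$ be generated by the
points~$(1,\alpha')$ with~$\alpha'$ conjugate to~$\alpha$, so~$\rho=2$.
The vector~$(2\pi i,2\pi i\theta)$ is a logarithmic direction
at~$\infty$, of weight~$1$. The vector~$(0,1)$ is a rational direction
at~$2$, of weight~$\rho+1$. If~$\|2^j\theta\|\le2^{-\eps j}$, then the
nearby fraction with denominator~$2^j$ approaches the first direction
with exponent at least~$1+\eps$ and the second with exponent~$1$. The
weighted sum of the exponents is at least~$\rho+2+\eps$. We will show
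that~$\rho+2$ is the most that can occur infinitely often.
\end{eg}

\begin{prop}\label{prop:finite}
Let~$S$ be a finite set of places containing~$\infty$. For
each~$v\in S$, let~$\ell_v$ be a direction at~$v$ of weight~$\omega_v$,
and let~$\nu_v\ge0$. Suppose that
\begin{equation}\label{eq:excess}
\sum_{v\in S}\omega_v\nu_v>\rho+2.
\end{equation}
Then, for any~$C_0>0$, only finitely many~$r\in\Q$ satisfy
\begin{equation}\label{eq:close}
d_v(r,\ell_v)\le C_0H(r)^{-\nu_v}\quad\text{for all }v\in S.
\end{equation}
\end{prop}

The proof compares the sizes of an interpolation determinant at all
places, in the manner of Laurent~\cite{Lau}. The shape of the
determinant, the truncation in Lemma~\ref{lem:outside}, and the division
of the rows into low and high ones are those
of~\cite[Part~I]{CC}. The use of a box of products of conjugates, so
that every embedding contributes, comes from~\cite{Ch2} and~\cite{CC}.

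Assume from now until the end of the proof that~\eqref{eq:close} has
infinitely many solutions. The function
\[
B\longmapsto\sum_{v\in S}\nu_v\bigl(B^{1-\omega_v/(\rho+2)}-B\bigr)-(1-B)
\]
vanishes at~$1$, and has negative derivative there
by~\eqref{eq:excess}. Fix a rational~$B\in(0,1)$ at which it is
positive. By continuity there are numbers~$\kappa>1$,~$A_v$
and~$\eta\in(0,1)$, and a rational~$\sigma>0$, with
\begin{equation}\label{eq:params}
(1+3\sigma)\kappa^{\rho+2}B<1,\qquad B<A_v<B\kappa^{\omega_v}<1,
\end{equation}
and
\begin{equation}\label{eq:gain}
G=\sum_{v\in S}\nu_v\bigl((1-\eta)A_v-B\bigr)-(1-B)>0.
\end{equation}
Fix independent elements~$g_1,\dots,g_\rho$ of~$\Gamma$, and
write~$g^c=\prod_jg_j^{c_j}$ for~$c\in\Z^\rho$. Below,~$C$ denotes
positive constants that depend only on the data fixed so far. In
particular they do not depend on~$m$, on the~$r_i$, or on~$D$.

For a large integer~$m$, put
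\[
Q=\lfloor\kappa^m\rfloor,\qquad K=Q^\rho,\qquad w'=m,\qquad w_0=mQ,
\]
and let~$\mathcal Q=\{0,\dots,Q-1\}^\rho$. Since~$w_0/w'=Q$, all five
conditions~\eqref{eq:volume} follow from~\eqref{eq:params} once~$m$ is
large. Choose distinct non-zero solutions~$r_1,\dots,r_m$
of~\eqref{eq:close} in turn, so that
\[
w_i=\lceil\log H(r_i)\rceil
\]
exceeds both~$m$ and the~$i$-th threshold of
Proposition~\ref{prop:interp}, and so that~$\chi_{r_i}$ takes distinct
values at the points~$g^c$,~$c\in\mathcal Q$. Write~$L_i=L_{r_i}$. Then
\begin{equation}\label{eq:small}
|L_i(\ell_v)|_v\le Ce^{(e_v-\nu_v)w_i}\quad\text{for }v\in S.
\end{equation}

Form the matrix with rows indexed by the~$(c,\lambda,\beta)$ such
that~$c\in\mathcal Q$ and~$m|\lambda|+\bw\cdot\beta/B<D$, with columns
indexed by the~$(\bh,\gamma)$ such that~$mQ|\bh|+\bw\cdot\gamma\le D$,
and with entries
\begin{equation}\label{eq:entry}
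[t^\lambda u^\beta]\;(g^c)^{\bh}(1+t_1)^{h_1}(1+t_2)^{h_2}
\prod_{i=1}^m\bigl(L_i(\log(1+t))+u_i\bigr)^{\gamma_i}\in E.
\end{equation}
Here square brackets extract a coefficient,
and~$y^{\bh}=y_1^{h_1}y_2^{h_2}$. Let~$M$ be the number of rows. By
Proposition~\ref{prop:interp}, for arbitrarily large~$D$ there is a
non-zero~$M\times M$ minor~$\Delta\in E$. Note that
\begin{equation}\label{eq:sizes}
Q|\bh|\le D/m,\qquad|\gamma|\le D/m,\qquad|\lambda|<D/m,
\end{equation}
and that the mean
\[
\bar\beta=\frac1{MD}\sum_{\text{rows}}\bw\cdot\beta
\]
lies in~$[0,B]$. Asymptotic notation refers to~$D\to\infty$ with
everything else fixed. Counting lattice points in simplices gives
\begin{equation}\label{eq:counts}
M\sim\frac{Q^\rho B^mD^{m+2}}{(m+2)!\,m^2\prod_iw_i},\qquad
|\{\delta\mid\bw\cdot\delta\le A_vD\}|
\sim\frac{A_v^mD^m}{m!\prod_iw_i}.
\end{equation}

Three lemmas are needed to estimate~$\Delta$.

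\begin{lem}\label{lem:outside}
Summing over all embeddings~$\iota:E\to\C_p$,
\[
\sum_{p\notin S}\sum_\iota\log|\iota\Delta|_p\le CMD/m.
\]
\end{lem}

\begin{proof}
Let~$J_i=\lfloor w_i/(mB)\rfloor$, and write~$L_i(\log(1+t))=U_i+V_i$,
where~$U_i$ consists of the terms of total degree at most~$J_i$ in~$t$.
Every term of~$V_i$ has order greater than~$w_i/B$, which is the order
of~$u_i$. The substitution~$u_i\mapsto u_i-V_i$ therefore acts
unipotently on~$D$-jets. It follows that~$\Delta$ is unchanged
if~$L_i(\log(1+t))$ is replaced by~$U_i$ in~\eqref{eq:entry}.

Let~$\Lambda_i=\lcm(1,\dots,J_i)\le4^{J_i}$. Then~$\Lambda_iU_i$ has
integer coefficients, so the new entries in column~$(\bh,\gamma)$ have
absolute value at most
\[
\exp\bigl(c_{p,\iota}Q|\bh|\bigr)\prod_i|\Lambda_i|_p^{-\gamma_i}.
\]
Here~$c_{p,\iota}\ge0$ depends only on the~$\iota(g_j)$, and vanishes for
all but finitely many~$p$. By the ultrametric
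inequality,~$|\iota\Delta|_p$ is at most the product of these bounds over
the columns. Now take logarithms and sum over~$p$ and~$\iota$,
using~\eqref{eq:sizes} and
\[
\sum_i\gamma_i\log\Lambda_i\le\frac{\log4}{mB}\,\bw\cdot\gamma\le CD/m.
\qedhere
\]
\end{proof}

Now fix~$v\in S$ and an embedding~$\iota:E\to\C_v$. We identify~$E$ with
its image and write~$|\cdot|$ for~$|\cdot|_v$ on~$\C_v$. Define a
vector~$\ell$ and a lattice~$\mathcal N\subset\Z^\rho$ as follows.

In the \emph{rational case}, when~$\ell_v$ is a rational direction,
put~$\ell=\ell_v$ and~$\mathcal N=\{\bn\mid g^{\bn}\in T_\ell\}$.
The~$g_j$ generate a subgroup of finite index in~$\Gamma$,
so~$\mathcal N$ has rank~$\omega_v-1$.

In the \emph{logarithmic case}, note that any two embeddings of~$E$
in~$\C_v$ differ by an element of~$\Gal(E/\Q)$. Since~$\Gamma$ is Galois
stable,~$\exp\ell_v$ is an element of infinite order in~$\Gamma$ under
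our identification. Hence there is a positive integer multiple~$\ell$
of~$\ell_v$, and a non-zero~$\bn\in\Z^\rho$, with~$\exp\ell=g^{\bn}$.
If~$v=p$ is finite, we take the multiple to
have~$|\ell_1|,|\ell_2|\le p^{-3}$. Put~$\mathcal N=\Z\bn$.

In either case~$\mathcal Q$ meets at most~$CQ^{\rho-\rank\mathcal N}$
cosets of~$\mathcal N$. Choose a representative in~$\mathcal Q$ for each
of these, and write~$c^\circ$ for the representative of the coset
of~$c$. Let the index~$k$ range over the integers
with~$|k|_\infty\le\max_j|\ell_j|_\infty D/(mQ)$ in the rational case, and over
all non-negative integers in the logarithmic case. Put~$\hat k=0$ in the
first case and~$\hat k=k$ in the second.

\begin{lem}\label{lem:rows}
There are row vectors~$R_{c^\circ,\delta,l,k}$, defined
for~$\bw\cdot\delta\le D$ and~$0\le l<D/m$, with the following
properties.
\begin{enumerate}
\item The entry of~$R_{c^\circ,\delta,l,k}$ in column~$(\bh,\gamma)$ has
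absolute value at most
\[
4^{-\hat k}\exp\bigl(CD/m+e_v\,\bw\cdot(\gamma-\delta)\bigr).
\]
\item Row~$(c,\lambda,\beta)$ of the matrix~\eqref{eq:entry} is equal to
\[
\sum_{\delta\ge\beta}\sum_{l,k}s_{\delta,l,k}R_{c^\circ,\delta,l,k}
\]
for scalars that depend on the row and satisfy
\[
|s_{\delta,l,k}|\le
\exp\bigl(CD/m+(e_v-\nu_v)\,\bw\cdot(\delta-\beta)\bigr).
\]
\end{enumerate}
\end{lem}

\begin{proof}
Choose~$\ell'\in\{(1,0),(0,1)\}$ not parallel to~$\ell$, and write
\[
\log(1+t)=x\ell+y\ell',
\]
where~$x$ and~$y$ are convergent power series in~$t$ without constant
term. For a series~$f=\sum_\lambda f_\lambda t^\lambda$, let~$|f|_\varrho$
be the sum of the numbers~$|f_\lambda|\varrho^{|\lambda|}$ if~$v=\infty$,
and their supremum if~$v$ is finite. This norm is submultiplicative,
and~$|f_\lambda|\le\varrho^{-|\lambda|}|f|_\varrho$. Fix~$\varrho\in(0,1)$
so small that~$|x|_\varrho$ and~$|y|_\varrho$ are at most~$1$
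if~$v=\infty$, and at most~$p^{-2}$ if~$v=p$.

We first find numbers~$\phi_k(\bh)$ and series~$\psi_{c,k}$ with
\begin{equation}\label{eq:split}
(g^c)^{\bh}e^{x\,\bh\cdot\ell}
=(g^{c^\circ})^{\bh}\sum_k\phi_k(\bh)\psi_{c,k}
\end{equation}
and
\begin{equation}\label{eq:splitbounds}
|\phi_k(\bh)|\le4^{-\hat k}e^{CD/m},\qquad
|\psi_{c,k}|_\varrho\le e^{CD/m}.
\end{equation}

In the rational case~$g^{c-c^\circ}=(\xi^{\ell_1},\xi^{\ell_2})$ for
some~$\xi\in E^\times$. Since~$\ell$ is primitive,~$\xi$ is a fixed
monomial in the two coordinates of this point,
so~$e^{-CQ}\le|\xi|\le e^{CQ}$. Let~$\phi_k(\bh)$ be~$1$
if~$\bh\cdot\ell=k$ and~$0$ otherwise, and
let~$\psi_{c,k}=\xi^ke^{kx}$. Then~\eqref{eq:split} holds,
and~\eqref{eq:splitbounds} follows from the bound on~$k$.

In the logarithmic case~$c=c^\circ+j\bn$ for an integer~$j$
with~$-Q<j<Q$, so the left side of~\eqref{eq:split}
is~$(g^{c^\circ})^{\bh}e^{(j+x)\bh\cdot\ell}$. Put
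\[
\phi_k(\bh)=\frac{(Q^{e_v}\,\bh\cdot\ell)^k}{k!},\qquad
\psi_{c,k}=\Bigl(\frac{j+x}{Q^{e_v}}\Bigr)^k.
\]
Then~$|\psi_{c,k}|_\varrho\le1$. If~$v=\infty$
then~$|\phi_k(\bh)|\le4^{-k}e^{4Q|\bh\cdot\ell|}$, and if~$v=p$
then~$|\phi_k(\bh)|\le p^{-3k}p^k\le4^{-k}$. In view
of~\eqref{eq:sizes}, this gives~\eqref{eq:split}
and~\eqref{eq:splitbounds}.

Next,~$(1+t_1)^{h_1}(1+t_2)^{h_2}=e^{x\,\bh\cdot\ell}e^{y\,\bh\cdot\ell'}$,
and
\begin{multline*}
[u^\beta]\prod_i\bigl(yL_i(\ell')+xL_i(\ell)+u_i\bigr)^{\gamma_i}\\
=\sum_{\beta\le\delta\le\gamma}\binom\gamma\delta\binom\delta\beta
\prod_i\bigl(yL_i(\ell')\bigr)^{\gamma_i-\delta_i}
\bigl(xL_i(\ell)\bigr)^{\delta_i-\beta_i}.
\end{multline*}
Define the entry of~$R_{c^\circ,\delta,l,k}$ in column~$(\bh,\gamma)$ to
be zero unless~$\delta\le\gamma$, and otherwise to be
\[
(g^{c^\circ})^{\bh}\,\phi_k(\bh)\binom\gamma\delta
\prod_iL_i(\ell')^{\gamma_i-\delta_i}\cdot
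[z^l]\bigl(z^{|\gamma-\delta|}e^{z\,\bh\cdot\ell'}\bigr),
\]
where~$z$ is an indeterminate. Put
\[
s_{\delta,l,k}=\binom\delta\beta\prod_iL_i(\ell)^{\delta_i-\beta_i}\cdot
[t^\lambda]\bigl(x^{|\delta-\beta|}y^l\psi_{c,k}\bigr).
\]
Substituting in~\eqref{eq:entry} gives the identity in~(2). Only
indices~$l\le|\lambda|<D/m$ contribute to it, because~$y$ has no constant
term.

It remains to check the bounds. By~\eqref{eq:sizes}, the
factor~$(g^{c^\circ})^{\bh}$ and the binomial coefficients have absolute
value at most~$e^{CD/m}$. The coefficient of~$z^l$ has absolute value at
most~$e^{|\bh|}$ if~$v=\infty$ and at most~$p^l$ if~$v=p$,
and~$|L_i(\ell')|\le e^{e_vw_i}$. Together with~\eqref{eq:splitbounds},
this proves~(1). The bound in~(2) follows from~\eqref{eq:small}
and~\eqref{eq:splitbounds}, since~$|\delta|\le D/m$
and~$\varrho^{-|\lambda|}\le e^{CD/m}$.
\end{proof}

\begin{lem}\label{lem:inside}
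If~$m$ is large enough in terms of the fixed data, then for
every~$v\in S$ and every~$\iota:E\to\C_v$,
\[
\frac{\log|\iota\Delta|_v}{MD}\le e_v(1-\bar\beta)
-\nu_v\bigl((1-\eta)A_v-\bar\beta\bigr)+\frac Cm+o(1).
\]
\end{lem}

\begin{proof}
Expand each row of~$\Delta$ by Lemma~\ref{lem:rows}. This
writes~$\Delta$ as an absolutely convergent sum, with one term for each
way of choosing indices~$(\delta,l,k)$ for all the rows. A term vanishes
unless the~$M$ quadruples~$(c^\circ,\delta,l,k)$ are distinct.
Since~$\bw\cdot\gamma\le D$ for every column, each term has absolute
value at most
\[
M!\,\exp\bigl(CMD/m+e_v(1-\bar\beta)MD\bigr)\cdot
2^{-\sum\hat k}\cdot W,
\]
where
\[
W=2^{-\sum\hat k}\exp\Bigl(-\nu_v\sum\bw\cdot(\delta-\beta)\Bigr)
\]
and the sums run over the rows. Both~$M!$ and the sum
of~$2^{-\sum\hat k}$ over all choices of indices
are~$e^{O(M\log D)}=e^{o(MD)}$. It is therefore enough to show, for
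large~$D$, that every non-zero term has
\begin{equation}\label{eq:W}
W\le\exp\Bigl(-\nu_v\bigl((1-\eta)A_v-\bar\beta\bigr)MD\Bigr).
\end{equation}

Call a row \emph{low} if its index~$\delta$
has~$\bw\cdot\delta\le A_vD$. If fewer than~$\eta M$ rows are low,
then~$\sum\bw\cdot\delta\ge(1-\eta)A_vMD$, and~\eqref{eq:W} holds.
Suppose then that at least~$\eta M$ rows are low. Put
\[
\Theta=\frac{Q^{\omega_v}}{m^3}\Bigl(\frac B{A_v}\Bigr)^m,
\]
which tends to infinity with~$m$ by~\eqref{eq:params}.

In the rational case there are at most~$CQ^{\rho-\omega_v+1}$ values
of~$c^\circ$, at most~$D/m+1$ values of~$l$, and at most~$CD/(mQ)+1$
values of~$k$. By~\eqref{eq:counts}, the number of quadruples available
to the low rows is at most~$CM/\Theta$ for large~$D$. If~$m$ is large
this is less than~$\eta M$, so two rows share a quadruple and the term
vanishes.

In the logarithmic case~$\omega_v=1$, and there are at
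most~$CQ^{\rho-1}$ values of~$c^\circ$. By~\eqref{eq:counts}, the
number~$N$ of triples~$(c^\circ,\delta,l)$ available to the low rows is
at most~$CM/(\Theta D)$ for large~$D$. In a non-zero term, rows that
share a triple have distinct values of~$k\ge0$. If~$n_1,\dots,n_N$ low
rows carry the various triples, then the Cauchy--Schwarz inequality gives
\[
\sum k\ge\sum_{j=1}^N\frac{n_j(n_j-1)}2\ge\frac{\eta^2M^2}{2N}-\frac M2
\ge\Bigl(\frac{\eta^2\Theta}{2C}-o(1)\Bigr)MD.
\]
Since~$\delta\ge\beta$ in every row, it follows for large~$m$
that~$W\le e^{-\nu_vMD}$. This implies~\eqref{eq:W}, because~$A_v<1$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:finite}]
Since~$\Delta\neq0$, the product formula gives
\[
\sum_v\sum_{\iota:E\to\C_v}\log|\iota\Delta|_v=0.
\]
Divide by~$[E:\Q]MD$ and apply Lemmas~\ref{lem:outside}
and~\ref{lem:inside} to obtain
\[
0\le(1-\bar\beta)-\sum_{v\in S}\nu_v\bigl((1-\eta)A_v-\bar\beta\bigr)
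+\frac Cm+o(1).
\]
The weights are at most~$\rho+1$, so~$\sum_v\nu_v>1$
by~\eqref{eq:excess}. The right side therefore increases
with~$\bar\beta$. Replacing~$\bar\beta$ by~$B$ and
using~\eqref{eq:gain} gives~$G\le C/m+o(1)$. Neither~$G$ nor~$C$ depends
on~$m$. Choosing first~$m$ large, then the~$r_i$, and finally~$D$ large,
we reach a contradiction.
\end{proof}

The main theorem now follows by Mahler's device of fixing the share that
each place contributes.

\begin{thm}\label{thm:main}
Let~$E$ be a Galois number field, and let~$\Gamma\subset(E^\times)^2$ be
a finitely generated, Galois stable group of rank~$\rho\ge1$. Let~$S$ be
a finite set of places of~$\Q$, and for each~$v\in S$ let~$\ell_v$ be a
logarithmic or rational direction at~$v$, of weight~$\omega_v$. Then, for
every~$\eps>0$,
\[
\prod_{v\in S}d_v(r,\ell_v)^{\omega_v}\ge H(r)^{-\rho-2-\eps}
\]
for all but finitely many~$r\in\Q$.
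\end{thm}

\begin{proof}
We may assume that~$\infty\in S$, since adjoining the
direction~$(0,1)$ at~$\infty$ multiplies the left side by a number that
is at most~$1$. Suppose that the inequality fails for infinitely
many~$r$. The functions~$d_v$ are bounded above, so there is a sequence
of such~$r$ along which~$-\log d_v(r,\ell_v)/\log H(r)$ tends to a
limit~$x_v\in[0,\infty]$ for each~$v\in S$.
Then~$\sum_v\omega_vx_v\ge\rho+2+\eps$. Choose real numbers~$\nu_v\ge0$
satisfying~\eqref{eq:excess}, with~$\nu_v<x_v$ if~$x_v>0$ and~$\nu_v=0$
otherwise. For a suitable~$C_0$, all late terms of the sequence
satisfy~\eqref{eq:close}. This contradicts
Proposition~\ref{prop:finite}.
\end{proof}

For a non-zero algebraic number~$\alpha$, write~$\Gamma_\alpha$ for the
group generated by its conjugates, so
that~$\rho(\alpha)=\rank\Gamma_\alpha$. As in the introduction,~$n^*$
denotes the part of~$n$ prime to a fixed finite set~$P$ of primes.

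\begin{cor}\label{cor:twologs}
Let~$\mu_1,\mu_2$ be non-z complex numbers such
that~$\alpha_1=e^{\mu_1}$ and~$\alpha_2=e^{\mu_2}$ are algebraic
and~$\xi=\mu_2/\mu_1$ is not rational. For every~$\eps>0$ there is a
constant~$c>0$ such that
\[
\Bigl|\xi-\frac ab\Bigr|\ge
\frac{c}{\max\{|a|,|b|\}^{\eps}\,(a^*)^{\rho(\alpha_1)+1}\,
(b^*)^{\rho(\alpha_2)+1}}
\]
for all non-zero integers~$a$ and~$b$. In
particular,~$|\xi-r|\ge cH(r)^{-\eps}$ whenever~$r$ is a ratio of smooth
integers.
\end{cor}

\begin{proof}
Cancelling a common factor of~$a$ and~$b$ can only increase the right
side, so assume that~$r=a/b$ is in lowest terms with~$b\ge1$. We may also
assume that~$|\xi-r|\le|\xi|/2$. Then~$|a|$ and~$b$ are both comparable
to~$H(r)$.

Put~$\Gamma=\Gamma_{\alpha_1}\times\Gamma_{\alpha_2}$
and~$\rho_j=\rho(\alpha_j)$. Since~$\xi$ is not rational, the
point~$(\alpha_1,\alpha_2)$ has infinite order.
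So~$\ell_\infty=(\mu_1,\mu_2)$ is a logarithmic direction,
and~$d_\infty(r,\ell_\infty)$ is comparable to~$|\xi-r|$. At each
prime~$p\in P$ dividing~$a$ take the direction~$(1,0)$, which has
weight~$\rho_1+1$ and distance~$|a|_p$. At each remaining~$p\in P$
take~$(0,1)$, which has weight~$\rho_2+1$ and distance~$|b|_p$. Only
finitely many systems of directions arise in this way.
Theorem~\ref{thm:main} therefore gives a constant~$c'>0$ with
\[
|\xi-r|\Bigl(\frac{a^*}{|a|}\Bigr)^{\rho_1+1}
\Bigl(\frac{b^*}{b}\Bigr)^{\rho_2+1}
\ge c'H(r)^{-\rho_1-\rho_2-2-\eps}
\]
for all but finitely many of the~$r$ under consideration. The exceptions
are absorbed into the constant, because~$\xi\notin\Q$.
\end{proof}

\begin{cor}\label{cor:angle}
Let~$\alpha=e^{2\pi i\theta}$ be algebraic, with~$\theta$ real and
irrational. For every~$\eps>0$ there is a constant~$c>0$ such that
\[
\|n\theta\|\ge c\,n^{-\eps}(n^*)^{-\rho(\alpha)-1}
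\quad\text{for all }n\ge1.
\]
Thus~\eqref{eq:headline} holds.
\end{cor}

\begin{proof}
Take~$0<\theta<1$, and let~$a$ be the integer nearest to~$n\theta$.
If~$a=0$ then~$\|n\theta\|\ge\theta$. Otherwise~$1\le a^*\le a\le n$.
Apply Corollary~\ref{cor:twologs} with~$\mu_1=2\pi i$
and~$\mu_2=2\pi i\theta$. Since~$\rho(1)=0$, it gives
\[
\|n\theta\|=n\Bigl|\theta-\frac an\Bigr|
\ge\frac{cn}{n^{\eps}\,a^*\,(n^*)^{\rho(\alpha)+1}}
\ge\frac{c}{n^{\eps}(n^*)^{\rho(\alpha)+1}}.\qedhere
\]
\end{proof}

\begin{cor}\label{cor:periodic}
Let~$T$ be an ergodic automorphism of the~$d$-torus with entropy~$h$.
For every~$\eps>0$ there are constants~$c_1,c_2>0$ with
\[
c_1e^{nh}n^{-\eps}(n^*)^{-d(d+2)/2}\le F_n(T)\le c_2e^{nh}
\quad\text{for all }n\ge1.
\]
In particular,~$\log F_n(T)=nh+o(\log n)$ as~$n\to\infty$ through the
smooth integers.
\end{cor}

\begin{proof}
If an eigenvalue~$\alpha$ has modulus one, then~$\alpha^{-1}$ is its
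complex conjugate, and its conjugates fall into reciprocal pairs.
Hence~$\rho(\alpha)\le d/2$. Apply~\eqref{eq:headline}, with~$\eps/d$ in
place of~$\eps$, to each factor in the last product
in~\eqref{eq:fix}.
\end{proof}

\begin{rmk}
The factor~$n^{-\eps}$ cannot be omitted from
Corollary~\ref{cor:angle} or Corollary~\ref{cor:periodic}. If~$P$
contains two primes, then by Furstenberg's theorem~\cite{Fur} the
points~$n\theta$ with~$n$ smooth are dense modulo one. Consequently,
for every ergodic~$T$ that is not hyperbolic, the
ratio~$F_n(T)e^{-nh}$ has lower limit zero along the smooth integers.
\end{rmk}

\section{Further examples}

We begin by completing the two examples of Section~3.

\begin{eg}
Let~$x\in(0,1)$ be algebraic, and suppose that its orbit
under~$f(x)=4x(1-x)$ does not contain~$\frac12$. Then
\[
\lim_{j\to\infty}\frac1j\log|(f^j)'(x)|=\log2.
\]
Indeed, the right side of~\eqref{eq:logistic} never vanishes.
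If~$\alpha$ is a root of unity, then~$|\alpha^{2^{j+1}}-1|$ takes only
finitely many values. If not, then it is~$e^{o(j)}$
by~\eqref{eq:headline} with~$P=\{2\}$.
\end{eg}

\begin{eg}
Let~$\theta$ be as in Corollary~\ref{cor:angle}, and let~$q\ge2$ be an
integer. If the~$j$-th digit of~$\theta$ in base~$q$ is followed by a run
of~$l$ digits all equal to~$0$, or all equal to~$q-1$,
then~$\|q^j\theta\|\le q^{-l}$. Hence~$l=o(j)$. This applies to the
angle in Example~\ref{eg:salem}, and to~$\arccos(\frac13)/\pi$.

The analogue of Mahler's theorem~\cite{Mah} on fractional parts of powers
holds as well. Let~$\theta>0$, and let~$a_j$ be the integer nearest
to~$\theta(3/2)^j$. Apply Corollary~\ref{cor:twologs}
with~$\mu_1=2\pi i$ and~$P=\{2,3\}$ to the fraction~$2^ja_j/3^j$.
Since~$(2^ja_j)^*\le a_j=O((3/2)^j)$, it follows for every~$\eps>0$ that
\[
\|\theta(3/2)^j\|>e^{-\eps j}
\]
once~$j$ is large.
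\end{eg}

\begin{eg}
Let~$M_n$ be the~$n$-fold cyclic branched cover of a knot in the
three-sphere, whose Alexander polynomial has leading coefficient~$a_0$,
roots~$\alpha_1,\dots,\alpha_d$ and logarithmic Mahler
measure~$\mathsf m$. If~$n$ is a prime power then~$H_1(M_n;\Z)$ is
finite, and by Fox's formula its order is
\[
|a_0|^n\prod_{i=1}^d|\alpha_i^n-1|.
\]
Gonz\'alez-Acu\~na and Short~\cite{GS} and Riley~\cite{Ril} showed that
the growth rate is~$\mathsf m$, and Fel'dman's bound gives an error
term~$O(\log n)$. The roots of unity among the~$\alpha_i$ contribute
factors taking finitely many values, none of them zero.
So~\eqref{eq:headline} gives, for every knot and every prime~$p$,
\[
\log|H_1(M_{p^j};\Z)|=p^j\mathsf m+o(j).
\]
\end{eg}

In the last example the logarithmic directions lie at the finite places.

\begin{eg}
Let~$\alpha,\alpha'$ be non-zero rationals with~$\alpha\neq\pm1$, both
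units at every prime of~$P$. Then, for every~$\eps>0$ and all large~$n$,
\begin{equation}\label{eq:padic}
\prod_{p\in P}|\alpha^n-\alpha'|_p\ge n^{-2-\eps}.
\end{equation}
To see this, let~$\Gamma$ be generated by~$(\alpha,\alpha')$,
so~$\rho=1$. Choose~$N\ge1$ such that~$\alpha^N$ and~$\alpha'^N$ are
congruent to~$1$ modulo~$p^2$ for each~$p\in P$.
Then~$\ell_p=(\log_p\alpha^N,\log_p\alpha'^N)$ is a logarithmic
direction, and for the rational number~$r=n$ we have
\[
d_p(r,\ell_p)=|\alpha'^N\alpha^{-nN}-1|_p\le|\alpha^n-\alpha'|_p.
\]
At~$\infty$ take the direction~$(0,1)$, which has weight~$1$ and
distance~$1/n$. Theorem~\ref{thm:main} now gives~\eqref{eq:padic}.

Thus the part of~$2^n-3$ composed of primes from any fixed finite set
is~$O(n^{2+\eps})$. The estimates of Yu~\cite{Yu} give a bound of the
form~$n^C$ that is effective, but in which~$C$ grows with the primes and
with the heights of~$\alpha$ and~$\alpha'$. The exponent
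in~\eqref{eq:padic} depends on neither. It is presumably not optimal,
since the expected value is~$1+\eps$.
\end{eg}

\begin{thebibliography}{99}

\bibitem{Ch1}
G.~V. Chudnovsky, \emph{Irrationality exponents of logarithmic numbers:
values, quotients, and graded approximation}, arXiv:2610.28079 (2026).

\bibitem{Ch2}
G.~V. Chudnovsky, \emph{Logarithms of algebraic numbers: the
irrationality exponent and the rank of conjugate ratios},
arXiv:2611.35134 (2026).

\bibitem{CC}
G.~V. Chudnovsky and D.~V. Chudnovsky, \emph{Linear forms in logarithms
of algebraic numbers and the rank of conjugate tuples},
arXiv:2611.39117 (2026).

\bibitem{Fel}
N.~I. Fel'dman, \emph{Improved estimate for a linear form of the
logarithms of algebraic numbers}, Mat. Sb. \textbf{77} (1968), 423--436.

\bibitem{Fur}
H.~Furstenberg, \emph{Disjointness in ergodic theory, minimal sets, and a
problem in Diophantine approximation}, Math. Systems Theory \textbf{1}
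(1967), 1--49.

\bibitem{Gel}
A.~O. Gelfond, \emph{Transcendental and algebraic numbers}, Dover, New
York, 1960.

\bibitem{GS}
F.~Gonz\'alez-Acu\~na and H.~Short, \emph{Cyclic branched coverings of
knots and homology spheres}, Rev. Mat. Univ. Complut. Madrid \textbf{4}
(1991), 97--120.

\bibitem{Lang}
S.~Lang, \emph{Elliptic curves: Diophantine analysis}, Springer, Berlin,
1978, introduction to Chapters~X and~XI.

\bibitem{Lau}
M.~Laurent, \emph{Sur quelques r\'esultats r\'ecents de transcendance},
Ast\'erisque \textbf{198--200} (1991), 209--230.

\bibitem{Lind}
D.~A. Lind, \emph{Dynamical properties of quasihyperbolic toral
automorphisms}, Ergodic Theory Dynam. Systems \textbf{2} (1982), 49--68.

\bibitem{Mah}
K.~Mahler, \emph{On the fractional parts of the powers of a rational
number~II}, Mathematika \textbf{4} (1957), 122--124.

\bibitem{Rid}
D.~Ridout, \emph{Rational approximations to algebraic numbers},
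Mathematika \textbf{4} (1957), 125--131.

\bibitem{Ril}
R.~Riley, \emph{Growth of order of homology of cyclic branched covers of
knots}, Bull. London Math. Soc. \textbf{22} (1990), 287--297.

\bibitem{Yu}
K.~Yu, \emph{$p$-adic logarithmic forms and group varieties~III}, Forum
Math. \textbf{19} (2007), 187--280.

\end{thebibliography}

\end{document}
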